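\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{On the diameter of the symmetric group: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diameter $\diam(G)$ of a finite group $G$ is the largest diameter of a
connected Cayley graph of $G$. Helfgott and Seress proved that
$\diam(G)\le \exp(O((\log n)^4\log\log n))$ for $G=\Sym(n)$ or $\Alt(n)$, by a
long argument that depends on the Classification of Finite Simple Groups.

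We give a short, self-contained proof of the stronger bound
\[\diam(G)\le \exp\left(O((\log n)^3)\right).\]
It uses neither the Classification nor any earlier diameter bound. The new
ingredient is a sharp threshold for the event that a random set of points is
fixed by a short word taking one given point to another.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Groups and their diameters}
Let $G$ be a finite group generated by a set $A$. The diameter of the Cayley
graph $\Gamma(G,A)$ is the least $\ell$ such that the words of length at most
$\ell$ in $A\cup A^{-1}$ exhaust $G$. Its maximum over all generating sets is
denoted by $\diam(G)$. Babai's conjecture \cite[Conj.~1.7]{BS92} asserts that
$\diam(G)\le(\log|G|)^{O(1)}$ for non-abelian simple $G$. For $\Alt(n)$, it
asks for a bound polynomial in $n$.

For $G=\Sym(n)$ or $\Alt(n)$, Babai and Seress \cite{BS88} obtained the bound
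$\exp((1+o(1))\sqrt{n\log n})$. Helfgott and Seress \cite{HS14} lowered it to
\begin{equation}\label{eq:hs}
\diam(G)\le\exp\left(O((\log n)^4\log\log n)\right),
\end{equation}
which is still recorded as the best known bound in \cite{EMST26}. Helfgott
\cite{Hel19} later gave a second, more streamlined proof, at the price of
another factor $\log\log n$ in the exponent. Both proofs proceed by induction on
$n$, passing through general transitive groups, and both need the
Classification of Finite Simple Groups to do so. Dona \cite{Don18} obtained a
weaker bound without the Classification, conditionally on a conjecture.

\subsection{Statement of results}
We prove \eqref{eq:hs} in the following stronger form.

\begin{main}
Let $G=\Sym(n)$ or $\Alt(n)$. If $n$ is larger than an absolute constant, then
\[\diam(G)\le\exp\left(100(\log n)^3\right).\]
\end{main}

The proof uses only the pigeonhole principle, linear algebra and elementary
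probability, and is given in full in \S\S\ref{sec:prelim}--\ref{sec:main}.

Known reductions carry the bound over to transitive groups and to the directed
diameter $\overrightarrow{\diam}(G)$, in which inverses of generators are not
allowed. The first of these reductions does depend on the Classification. The
corollary is not used in the rest of the paper.

\begin{cor}
If $G$ is a transitive permutation group of degree $n$, then $\diam(G)$ and
$\overrightarrow{\diam}(G)$ are at most $\exp(O((\log n)^3))$.
\end{cor}
\begin{proof}
By \cite[Props.~4.6 and 4.15]{Hel19}, which amend \cite[Thm.~1.4]{BS92}, there
are integers $m_i\ge5$ with $\prod_i m_i\le n$ and
$\diam(G)\le e^{O((\log n)^2)}\prod_i\diam(\Alt(m_i))$. Apply the Main Theorem
and $\sum_i(\log m_i)^3\le(\log n)^3$. Finally,
$\overrightarrow{\diam}(G)=O(\diam(G)(\log|G|)^2)$ for every finite group $G$,
by \cite[Cor.~2.3]{Bab06}.
\end{proof}

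\subsection{General approach}
We compare two properties that the ball $A^\ell$ of radius $\ell$ may have:
\begin{itemize}
\item it is \emph{$t$-transitive}, that is, it takes any $t$-tuple of distinct
points to any other;
\item it has \emph{no base of size $m$}, that is, every set of $m$ points is
fixed pointwise by one of its non-identity elements.
\end{itemize}
Once $\ell$ and $t$ are moderately large, each property implies the other for a
ball whose radius is larger by a factor $n^{O(1)}$. Passing from the first to
the second, we gain: $m$ can be about $(1+1/\log n)t$. Passing back, we lose
only half of that gain. So $O((\log n)^2)$ round trips bring us to $m=n-3$. At
that point we have a short transposition or $3$-cycle, and the theorem follows.

\subsection{Relation to previous work}
The passage from transitivity to bases (Prop.~\ref{prop:creation}) is a version
of the \emph{creation} step of Helfgott and Seress \cite[Lem.~6.1]{HS14}, in
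which a setwise stabilizer acts by conjugation on a few elements of a pointwise
stabilizer. The plan of iterating on the length of a stabilizer chain is also
theirs. It builds on work of Sims \cite{Sim70}, Babai \cite{Bab82} and Pyber
\cite{Pyb93}. Proposition~\ref{prop:gens} is a weaker and easier substitute
for \cite[Cor.~4.7]{HS14}. The use of short random walks to imitate uniformly
random permutations comes from \cite{BBS04}, and the commutator that produces a
$3$-cycle is classical \cite{Boc89}.

What is new is the passage back (Prop.~\ref{prop:organise}). At the
corresponding point, \cite{HS14} and \cite{Hel19} adapt Babai's splitting lemma.
This loses a factor $\log n$ in the number of points, and it yields only large
orbits, not transitivity. The stabilizers that arise may then generate groups
other than alternating or symmetric ones, and this is why those papers need an
induction on $n$ and the Classification. We lose only a factor $1+O(1/\log n)$,
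and we obtain full transitivity, so that no such case occurs. We can also do
without the Bochert--Liebeck theory of large subsets of $\Sym(n)$, and without
the theorem of \cite{BBS04} on generators of small support.

The principle that symmetry forces a monotone event to have a sharp threshold
is due to Friedgut and Kalai \cite{FK96} and Bourgain and Kalai \cite{BK97}.
Our use of it is analogous to its use in the proof that Reed--Muller codes
achieve capacity on erasure channels \cite{KKM17}, with bases in the role of
sets of coordinates that determine a codeword. The case we need
(Lemma~\ref{lem:threshold}) requires no hypercontractivity. It follows from a
standard Fourier expansion for a nested pair of random sets; see
\cite[Ch.~8]{OD14} and \cite{Lif20}. Analytic methods of a different kind give
diameter bounds for dense generating sets in \cite{KL23}.

\subsection{Outline}
Here is a sketch of the new step. Given two points $\alpha,\beta$, call a set
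$S$ of other points \emph{free} if some short word fixes $S$ pointwise and takes
$\alpha$ to $\beta$. Subsets of free sets are free. If there is no base of size
$m$, then, for some $\alpha$ and $\beta$, a random $m$-set is free with
probability at least $n^{-2}$.

Now let $k$ be about $(\log n)^2$. Words of length $n^{k+2}$ can fix $\alpha$
and $\beta$ and move any $k$ other points wherever we like. Conjugation by such
a word changes lengths by an \emph{additive} amount, which is negligible when
``short'' means ``of length at most $\ell$'' and $\ell$ is much larger than
$n^{k}$. Freeness is thus almost invariant under a $k$-transitive set. This
makes its threshold very sharp: a random set only slightly smaller than $m$ is
free with probability close to $1$. A union bound then gives a stabilizer chain
all of whose orbits are as large as possible, and hence multiple transitivity.

\section{Notation}

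From now on, $n$ is larger than a suitable absolute constant, and $G$ is
$\Sym(n)$ or $\Alt(n)$, acting on $[n]=\{1,\dots,n\}$. We fix a generating set
$A$ of $G$. Adding inverses and the identity $e$ does not change the diameter,
so we assume that $A=A^{-1}$ and $e\in A$. For a set $B$ of permutations,
$B^\ell$ is the set of products of $\ell$ elements of $B$. The \emph{length}
$\|g\|$ of $g\in G$ is the least $\ell\ge 0$ with $g\in A^\ell$.

Permutations act on the right: $\alpha^g$ is the image of $\alpha$ under $g$,
and $y^g=g^{-1}yg$. The set of points moved by $g$ is $\supp(g)$. We write
$B_{(\Sigma)}$ for the set of elements of $B$ that fix every point of $\Sigma$.
The set $B$ is \emph{$t$-transitive} if, for any two $t$-tuples of distinct
points, some element of $B$ takes the first to the second. It has \emph{no base
of size $m$} if $B_{(\Sigma)}$ contains a non-identity element whenever
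$|\Sigma|=m$.

If $\phi$ is a function on the subsets of a finite set, $\E_j\phi$ is its
average over the subsets of size $j$. Logarithms are natural unless a base is
shown.

\section{Preliminaries on words and stabilizer chains}\label{sec:prelim}

\begin{lem}\label{lem:start}
For $1\le t\le n-2$, the set $A^{n^t}$ is $t$-transitive.
\end{lem}
\begin{proof}
Join each $t$-tuple of distinct points to its images under $A$. Since $G$ is
$t$-transitive, this gives a connected graph, and it has at most $n^t$
vertices.
\end{proof}

\begin{lem}\label{lem:chain}
Let $B=B^{-1}\subseteq\Sym(n)$, and let $\alpha_1,\dots,\alpha_j$ be distinct
points. Suppose that, for every $i\le j$ and every
$\beta\notin\{\alpha_1,\dots,\alpha_{i-1}\}$, some element of $B$ fixes
$\alpha_1,\dots,\alpha_{i-1}$ and takes $\alpha_i$ to $\beta$. Then $B^{2j}$ is
$j$-transitive.
\end{lem}
\begin{proof}
If a $j$-tuple of distinct points begins with $\alpha_1,\dots,\alpha_{i-1}$,
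then some element of $B$ takes it to one that begins with
$\alpha_1,\dots,\alpha_i$. Hence $B^j$ takes every such tuple to
$(\alpha_1,\dots,\alpha_j)$.
\end{proof}

\begin{lem}\label{lem:finish}
If $A^\ell$ has no base of size $n-3$, then
$\diam(\Gamma(G,A))\le n(\ell+2n^3)+1$.
\end{lem}
\begin{proof}
The set $A^\ell$ contains a transposition or a $3$-cycle. By
Lemma~\ref{lem:start}, $A^{\ell+2n^3}$ contains all transpositions or all
$3$-cycles. In either case, every even permutation is a product of at most $n$
of these. If $G=\Sym(n)$, then $A$ contains an odd permutation, which accounts
for the other coset.
\end{proof}

\section{Random walks and generation}\label{sec:walks}

The aim of this section is to find very few short words that generate a
transitive group. Throughout, $\Omega$ is a set of size $N$, with $2\le N\le n$,
and $B\subseteq\Sym(\Omega)$ is a $2$-transitive set.

\subsection{Random walks}
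The following is Doeblin's classical mixing argument.

\begin{lem}\label{lem:walk}
There is a random element $y$ of $B^{n^3}$ such that, for all
$\alpha,\beta\in\Omega$ (equal or not) and all $f:\Omega^2\to[-1,1]$,
\[\left|\E f(\alpha^y,\beta^y)-\E f(\alpha^\pi,\beta^\pi)\right|\le n^2e^{-n},\]
where $\pi$ is uniformly distributed on $\Sym(\Omega)$.
\end{lem}
\begin{proof}
There are $M=N(N-1)$ ordered pairs of distinct points. For any two such pairs,
choose an element of $B$ taking the first to the second. Let $y$ be the product
of $n^3$ independent uniform samples from this list of $M^2$ elements.

The transition matrix $Q$ of a single step, acting on pairs, is doubly
stochastic, and its entries are at least $M^{-2}$. So
$Q=M^{-1}U+(1-M^{-1})Q'$, where all entries of $U$ equal $1/M$ and $Q'$ is
doubly stochastic. Since $UQ'=Q'U=U^2=U$, we have
\[Q^{n^3}=(1-\theta)U+\theta\,(Q')^{n^3},\qquad
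\theta=(1-M^{-1})^{n^3}\le e^{-n}.\]
Thus each entry of $Q^{n^3}$ is within $e^{-n}$ of $1/M$. This proves the claim
for $\alpha\ne\beta$. If $\alpha=\beta$, regard $f(\alpha^y,\alpha^y)$ as a
function of $(\alpha^y,\gamma^y)$ for any $\gamma\neq\alpha$.
\end{proof}

\subsection{Generators}
For the rest of the paper, we put
\begin{equation}\label{eq:r}
r=1+\lceil\log_2\log_2 n\rceil .
\end{equation}

\begin{prop}\label{prop:gens}
There are $y_1,\dots,y_r\in B^{n^3}$ such that $\langle y_1,\dots,y_r\rangle$ is
transitive on $\Omega$.
\end{prop}
\begin{proof}
We choose the $y_i$ one at a time, among the values of the random element $y$
of Lemma~\ref{lem:walk}. Let $d_i+1$ be the number of orbits of
$\langle y_1,\dots,y_i\rangle$. We will arrange that
\begin{equation}\label{eq:square}
\frac{d_1}{N-1}\le\frac12,\qquad
\frac{d_{i+1}}{N-1}\le\left(\frac{d_i}{N-1}\right)^2 .
\end{equation}
This gives $d_r/(N-1)\le 2^{-2^{r-1}}\le 1/n$, and so $d_r=0$, as required.

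The expected number of fixed points of $y$ is at most $1+n^3e^{-n}<2$. We can
therefore choose $y_1$ with at most one fixed point, and then
$d_1\le (N-1)/2$.

Suppose $y_1,\dots,y_i$ have been chosen. Let $V\subseteq\mathbb{R}^\Omega$ be
the space of functions that have sum $0$ and are invariant under
$y_1,\dots,y_i$; its dimension is $d_i$. Let $P$ be the matrix of the orthogonal
projection onto $V$. It has trace $d_i$, its rows sum to $0$, and its entries
lie in $[-1,1]$. The matrix $P_y$ with entries $P(\alpha^y,\beta^y)$ is the
orthogonal projection onto the space $V_y$ of functions
$\alpha\mapsto v(\alpha^y)$, $v\in V$. A $y$-invariant element of $V$ lies in
$V\cap V_y$. Hence, if we take $y_{i+1}=y$, then
\[d_{i+1}\le\dim(V\cap V_y)\le\tr(PP_y)
=\sum_{\alpha,\beta\in\Omega}P(\alpha,\beta)P(\alpha^y,\beta^y).\]
(For the second inequality, note that $\tr(PP_y)=\sum_v|P_yv|^2$, where $v$ runs
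through an orthonormal basis of $V$ extending one of $V\cap V_y$.)

For uniform $\pi$, the mean of $P(\alpha^\pi,\beta^\pi)$ is $d_i/N$ if
$\alpha=\beta$, and $-d_i/(N(N-1))$ otherwise. By Lemma~\ref{lem:walk},
\[\E\tr(PP_y)\le\frac{d_i^2}{N}+\frac{d_i^2}{N(N-1)}+n^4e^{-n}
<\frac{d_i^2+1}{N-1}.\]
So some choice of $y_{i+1}$ gives $(N-1)d_{i+1}<d_i^2+1$. Both sides are
integers, and \eqref{eq:square} follows.
\end{proof}

\section{The threshold lemma and its consequences}\label{sec:threshold}

To read the next lemma, think of $\psi$ as the indicator function of a family
closed under taking subsets, and of $\phi$ as that of its complement. The
conclusion is that the family cannot be noticeably large at size $m$ unless it
contains nearly all sets of size $j$.

\begin{lem}[Threshold Lemma]\label{lem:threshold}
Let $\Omega$ be a set of size $N<n$. Let $1\le j<m<N$, $k\ge1$ and $\eta\ge0$.
Let $\phi,\psi$ be functions from the subsets of $\Omega$ to $[0,1]$ such that
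\begin{enumerate}
\item[(a)] $\phi(S)\psi(R)=0$ whenever $S\subseteq R$;
\item[(b)] for all $T,T'\subseteq\Omega$ with $|T|=|T'|\le k$, there is an
$h\in\Sym(\Omega)$ such that $T^h=T'$ and $|\phi(S^h)-\phi(S)|\le\eta$ for all
$S\subseteq\Omega$.
\end{enumerate}
Then
\[\E_j\phi\cdot\E_m\psi\le n^2\left(n^k\eta+(j/m)^{k/2}\right).\]
\end{lem}
\begin{proof}
Let $p=j/N$ and $q=m/N$. Form a random set $R$ by including each point of
$\Omega$ independently with probability $q$. Form $S\subseteq R$ by keeping each
point of $R$ independently with probability $j/m$, so that a given point lies in
$S$ with probability $p$. As $T$ runs through the subsets of $\Omega$, the
functions
\[\chi_T(S)=\prod_{\alpha\in T}\frac{1_S(\alpha)-p}{\sqrt{p(1-p)}},\qquad
\chi'_T(R)=\prod_{\alpha\in T}\frac{1_R(\alpha)-q}{\sqrt{q(1-q)}}\]
form orthonormal bases for the functions of $S$ and of $R$, respectively. Since
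distinct points behave independently, $\E\,\chi_T(S)\chi'_{T'}(R)$ is $0$ for
$T\ne T'$, and is $\rho^{|T|}$ for $T=T'$, where
\[\rho=\frac{p-pq}{\sqrt{p(1-p)q(1-q)}}
=\sqrt{\frac{p(1-q)}{q(1-p)}}\le\sqrt{\frac jm}.\]

Fix $\pi\in\Sym(\Omega)$, and put $u(S)=\phi(S^\pi)-\phi(S)$. Write
$\hat u(T)=\E\,u(S)\chi_T(S)$, and similarly $\hat\phi(T)$; write
$\hat\psi(T)=\E\,\psi(R)\chi'_T(R)$. By (a),
\begin{equation}\label{eq:expand}
\E\,\phi(S^\pi)\psi(R)=\E\,u(S)\psi(R)=\sum_T\rho^{|T|}\hat u(T)\hat\psi(T).
\end{equation}
As $|u|,|\psi|\le1$, Cauchy--Schwarz and Parseval show that the terms with
$|T|>k$ contribute at most $\rho^k$.

Now let $|T|\le k$, and take $h$ as in (b), with $T'=T^\pi$. The distribution
of $S$ is invariant under all permutations, so
\[\E\,\phi(S^\pi)\chi_T(S)=\hat\phi(T^\pi)=\hat\phi(T^h)
=\E\,\phi(S^h)\chi_T(S).\]
Hence $|\hat u(T)|\le\eta\,\E|\chi_T(S)|\le\eta$. There are at most
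$(N+1)^k\le n^k$ such sets $T$, and $|\hat\psi(T)|\le1$. So \eqref{eq:expand}
gives
\begin{equation}\label{eq:everypi}
\E\,\phi(S^\pi)\psi(R)\le n^k\eta+(j/m)^{k/2}\qquad
\text{for every $\pi\in\Sym(\Omega)$.}
\end{equation}

Average \eqref{eq:everypi} over $\pi$. Given $S$ and $R$, the set $S^\pi$ is
uniform among the sets of size $|S|$. The average of the left side is therefore
at least
\[\Prob(|R|=m,\ |S|=j)\cdot\E_j\phi\cdot\E_m\psi .\]
If the mean of a binomial variable is an integer, it is also a most likely
value. Thus $\Prob(|R|=m)\ge1/(N+1)$ and
$\Prob(|S|=j\mid|R|=m)\ge1/(m+1)$. Both bounds are at least $1/n$, and the lemma
follows.
\end{proof}

We apply the lemma to a truncation of a word-length function. Nothing like
closure of $A^\ell$ under multiplication is needed.

\begin{prop}\label{prop:organise}
Let $1\le j<m\le n-3$ and $1\le k\le n-4$, and suppose that
\[(j/m)^{k/2}\le n^{-7},\qquad \ell\ge n^{2k+10}.\]
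If $A^\ell$ has no base of size $m$, then $A^{6n\ell}$ is $j$-transitive.
\end{prop}
\begin{proof}
For distinct points $\alpha,\beta$ and $S\subseteq[n]\setminus\{\alpha,\beta\}$,
define
\[\lambda_{\alpha,\beta}(S)=\min\{\|g\|: g\in G_{(S)},\ \alpha^g=\beta\},\]
with $\min\emptyset=\infty$. This is a non-decreasing function of $S$.
Conjugating $g$ by an element $h\in G$, we see that
\begin{equation}\label{eq:lip}
\lambda_{\alpha^h,\beta^h}(S^h)\le\lambda_{\alpha,\beta}(S)+2\|h\|.
\end{equation}

By hypothesis, for every $m$-set $R$ there are distinct $\alpha,\beta\notin R$
with $\lambda_{\alpha,\beta}(R)\le\ell$. Some pair $(\alpha,\beta)$ must serve
for at least $n^{-2}\binom nm$ sets $R$. Fix such a pair. On the subsets of
$\Omega=[n]\setminus\{\alpha,\beta\}$, define
\[\psi(R)=\begin{cases}1&\text{if }\lambda_{\alpha,\beta}(R)\le\ell,\\
0&\text{otherwise,}\end{cases}\qquad
\phi(S)=\begin{cases}0&\text{if }\lambda_{\alpha,\beta}(S)\le\ell,\\
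1&\text{if }\lambda_{\alpha,\beta}(S)\ge2\ell,\\
\lambda_{\alpha,\beta}(S)/\ell-1&\text{otherwise.}\end{cases}\]
Then $\E_m\psi\ge n^{-2}$.

Condition (a) of Lemma~\ref{lem:threshold} holds because
$\lambda_{\alpha,\beta}$ is non-decreasing. To check (b), let $T,T'\subseteq\Omega$
have the same size, at most $k$. By Lemma~\ref{lem:start}, some $h$ with
$\|h\|\le n^{k+2}$ fixes $\alpha$ and $\beta$ and takes $T$ to $T'$. By
\eqref{eq:lip}, applied to $h$ and to $h^{-1}$,
\[|\phi(S^h)-\phi(S)|\le 2n^{k+2}/\ell\le n^{-k-7}
\qquad\text{for all $S\subseteq\Omega$.}\]
So the lemma applies with $\eta=n^{-k-7}$, and yields
\[\E_j\phi\le n^4\left(n^{-7}+n^{-7}\right)\le n^{-2}.\]

In particular, a uniformly random $j$-subset $S$ of $\Omega$ has
$\lambda_{\alpha,\beta}(S)\ge2\ell$ with probability at most $n^{-2}$. By
monotonicity, the same holds for a uniformly random subset of any smaller size.
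Moreover, $(\alpha,\beta)$ can be taken to any other pair by an element of
length at most $n^2\le\ell/2$. By \eqref{eq:lip}, we conclude that
\begin{equation}\label{eq:allpairs}
\Prob\left(\lambda_{\gamma,\delta}(S)>3\ell\right)\le n^{-2}
\end{equation}
for \emph{all} distinct $\gamma,\delta\in[n]$, when $S$ is a uniformly random
subset of $[n]\setminus\{\gamma,\delta\}$ of any given size at most $j$.

Now choose a tuple $(\alpha_1,\dots,\alpha_j)$ of distinct points of $[n]$
uniformly at random. For $1\le i\le j$ and $\delta\in[n]$, consider the event
\[\delta\notin\{\alpha_1,\dots,\alpha_i\}\quad\text{and}\quad
\lambda_{\alpha_i,\delta}(\{\alpha_1,\dots,\alpha_{i-1}\})>3\ell .\]
Conditionally on its first clause and on the value of $\alpha_i$, the set
$\{\alpha_1,\dots,\alpha_{i-1}\}$ is a uniform $(i-1)$-subset of
$[n]\setminus\{\alpha_i,\delta\}$. By \eqref{eq:allpairs}, the event has
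probability at most $n^{-2}$. There are $jn<n^2$ such events, so some tuple
avoids all of them. This tuple satisfies the hypothesis of
Lemma~\ref{lem:chain} with $B=A^{3\ell}$. Hence $A^{6j\ell}$ is $j$-transitive,
and so is $A^{6n\ell}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

It remains to carry out the step in which we gain. A $t$-transitive set
permutes any $t-2$ points in all possible ways, and we spend this freedom on
fixing further points. Recall that $r$ was defined in \eqref{eq:r}.

\begin{prop}\label{prop:creation}
Let $4\le t\le m\le n-3$, and suppose that
\begin{equation}\label{eq:pigeon}
(t-2)!>n^{r(m-t+2)}.
\end{equation}
If $A^\ell$ is $t$-transitive, then $A^{3n^3\ell}$ has no base of size $m$.
\end{prop}
\begin{proof}
Let $X\subseteq[n]$ have size $m$. We must find a non-identity element of length
at most $3n^3\ell$ that fixes $X$ pointwise. Choose $\Sigma\subseteq X$ of size
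$t-2$, put $\Omega=[n]\setminus\Sigma$, and choose $\alpha\in\Omega$.

The set $(A^\ell)_{(\Sigma)}$ is $2$-transitive on $\Omega$. By
Prop.~\ref{prop:gens}, there are $y_1,\dots,y_r\in(A^{n^3\ell})_{(\Sigma)}$
generating a group that is transitive on $\Omega$. For each
$\sigma\in\Sym(\Sigma)$, choose $b_\sigma\in A^\ell$ that acts as $\sigma$ on
$\Sigma$ and fixes $\alpha$. The conjugates $y_i^{b_\sigma}$ fix $\Sigma$
pointwise, and have length at most $(n^3+2)\ell$.

For each $\sigma$, record the images of the $m-t+2$ points of
$X\setminus\Sigma$ under $y_1^{b_\sigma},\dots,y_r^{b_\sigma}$. By
\eqref{eq:pigeon}, two distinct permutations $\sigma,\tau$ have the same record.
Then $y_i^{b_\sigma}$ and $y_i^{b_\tau}$ agree on all of $X$, for every $i$. If
$y_i^{b_\sigma}\neq y_i^{b_\tau}$ for some $i$, then
$y_i^{b_\sigma}(y_i^{b_\tau})^{-1}$ is the element we want.

Otherwise, $c=b_\sigma b_\tau^{-1}$ commutes with every $y_i$. Its set of fixed
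points is then invariant under $\langle y_1,\dots,y_r\rangle$ and contains
$\alpha$, so it contains $\Omega$. Since $\sigma\ne\tau$, we have
$\emptyset\neq\supp(c)\subseteq\Sigma$. Pick $\delta\in\supp(c)$, and pick
$g\in A^\ell$ that agrees on $\Sigma$ with the transposition
$(\delta\;\alpha)$. The conjugate $c^g$ depends only on the restriction of $g$
to $\supp(c)$. Therefore
\[c^{-1}c^g=c^{-1}(\delta\;\alpha)\,c\,(\delta\;\alpha)
=(\delta^c\;\alpha)(\delta\;\alpha).\]
This is a $3$-cycle of length at most $6\ell$. As $|X|\le n-3$, some element of
$A^\ell$ conjugates it to a $3$-cycle with support outside $X$. That $3$-cycle
has length at most $8\ell$, and fixes $X$ pointwise.
\end{proof}

The theorem follows by applying Propositions~\ref{prop:creation} and
\ref{prop:organise} alternately.

\begin{proof}[Proof of the Main Theorem]
Put $L=\log n$ and $k=\lceil42L^2\rceil$. Suppose that
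\begin{equation}\label{eq:state}
\text{$A^\ell$ is $t$-transitive,}\qquad k\le t\le n-3,\qquad \ell\ge n^{2k+10}.
\end{equation}
By Lemma~\ref{lem:start}, this is true for $t=k$ and $\ell=n^{2k+10}$. Let
\[m=\min\left(n-3,\ \lceil(1+1/L)t\rceil\right).\]
Then $m-t+2\le t/L+3$. Since $t\ge L^2$, we have, uniformly in $t$ as
$n\to\infty$,
\[\log n^{r(m-t+2)}\le r(t+3L)=\left(\frac1{\log2}+o(1)\right)t\log L,\]
whereas
\[\log\left((t-2)!\right)=(1-o(1))\,t\log t\ge(2-o(1))\,t\log L .\]
As $1/\log2<2$, condition \eqref{eq:pigeon} holds. By
Prop.~\ref{prop:creation}, $A^{3n^3\ell}$ has no base of size $m$.

If $m=n-3$, we stop. If not, let $j=\lceil(1+1/(2L))t\rceil$. Then
\[\frac jm\le\frac{1+1/(2L)+1/t}{1+1/L}\le1-\frac1{3L},\qquad\text{so}\qquad
\left(\frac jm\right)^{k/2}\le e^{-k/(6L)}\le n^{-7}.\]
By Prop.~\ref{prop:organise}, applied with $3n^3\ell$ in place of $\ell$, the
set $A^{18n^4\ell}$ is $j$-transitive. Thus \eqref{eq:state} holds with
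$(j,n^5\ell)$ in place of $(t,\ell)$, and we repeat.

Each repetition multiplies $t$ by at least $1+1/(2L)$, and $t$ stays below $n$.
So we stop after at most $3L^2$ repetitions, with $\ell\le n^{2k+10+15L^2}$. At
that point $A^{3n^3\ell}$ has no base of size $n-3$, and Lemma~\ref{lem:finish}
gives
\[\diam(\Gamma(G,A))\le n(3n^3\ell+2n^3)+1\le n^{2k+15+15L^2}
=e^{(99+o(1))L^3}.\]
This is at most $\exp(100(\log n)^3)$ once $n$ exceeds an absolute constant, and
$A$ was an arbitrary generating set.
\end{proof}

\end{document}
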